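# Ben Efraim's isoperimetric conjecture holds up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben Efraim conjectured that initial segments of the lexicographic order minimise the edge boundary in the transposition graph on $S_n$. We prove this for all $n$ and all set sizes, up to an absolute constant number of edges. We prove it exactly for all sizes $j\cdot N!$ with $j\le N+1$, and for all sizes divisible by an absolute constant. The remaining cases reduce to a finite check.

## 1. Introduction

The transposition graph $T_n$ has vertex set $S_n$, and two permutations are adjacent if they differ by a transposition. For $A\subseteq S_n$, let $e(A)$ be the number of edges inside $A$, let $d(A)=2e(A)/|A|$, and let $\partial A$ be the edge boundary. Thus $|\partial A|=\binom n2|A|-2e(A)$. Let $L_m$ consist of the first $m$ permutations in lexicographic order. A *$t$-coset* is the set of all permutations taking prescribed values at $t$ positions.

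**Conjecture (Ben Efraim [2]; see [1, 5]).** Every $A\subseteq S_n$ satisfies $|\partial A|\ge|\partial L_{|A|}|$.

This is the analogue for $S_n$ of the edge isoperimetric theorem for the cube. To my knowledge, the best previous results are the following.

- The spectral gap of $T_n$, computed by Diaconis and Shahshahani [4], gives the conjecture when $(n-1)!$ divides $|A|$.
- Ellis, Filmus and Friedgut [5] proved it for $|A|=(n-t)!$ when $n$ is sufficiently large in terms of $t$, with $t$-cosets as the only extremal sets. They also gave an asymptotically sharp bound for sets of size $n!/\mathrm{poly}(n)$.
- For smaller sets, the log-Sobolev inequality [3, 10] gives bounds that lose a constant factor. Hypercontractivity gives expansion bounds for pseudorandom sets [7].

We prove three results, each uniform in $n$.

**Theorem 1.** For all $n,N\ge1$ and all nonempty $A\subseteq S_n$,
$$d(A)\le \binom N2-1+\frac{|A|}{N!}.$$
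Consequently, the conjecture holds whenever $|A|=j\cdot N!$ with $1\le j\le N+1$. For every $n$ and every $t<n$, the extremal sets of size $(n-t)!$ are exactly the $t$-cosets.

**Theorem 2 (main theorem).** There is an absolute constant $K\in\mathbb N$ with the following properties.

1. Every $A\subseteq S_n$, for every $n$, satisfies $|\partial A|\ge|\partial L_{|A|}|-K$.
2. If $K$ divides $|A|$, then $|\partial A|\ge|\partial L_{|A|}|$.
3. If the conjecture holds for subsets of $S_{2K}$ of size at most $K$, then it holds in full.

**Theorem 3 (dimension-free stability).** Let $n\ge N\ge6000$. Suppose $A\subseteq S_n$ has $|A|=N!$ and $|\partial A|\le|\partial L_{N!}|+\varepsilon N|A|$. Then some $(n-N)$-coset contains at least $(1-5\varepsilon)|A|$ elements of $A$.

The constant $K$ is very large, and I have not carried out the finite check in Theorem 2(3). For general sizes, the conjecture is therefore settled here up to $K$ edges rather than exactly.

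**Method.** We adapt the strategy of Keevash and Long [9] for the cube. They split a dimension-free *isoperimetric excess* among the sections of a set and find structure in sections of small excess. They transfer this structure back to obtain an influential coordinate, and then induct along that coordinate.

Here a quadratic excess replaces their entropic one. Lemma 4 plays the role of their partitioning lemma, and Lemmas 5 and 6 supply the influential coordinate. Induction on sections is classical for the cube [8], and averaging it over positions is familiar from [10].

Theorems 1 and 3 are proved from scratch. One step of Theorem 2 uses the spectrum of $T_n$ and a theorem of Filmus [6].

## 2. Sections and excess

A *cell* is a set $\{\sigma:\sigma(i)=v\}$. The cells with a given $i$ form a *row*, and those with a given $v$ form a *column*. Rows and columns are *lines*. We repeatedly use the following fact:

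> Every vertex outside a cell has exactly one neighbour in that cell.

A *section* of $A$ is its intersection with a cell. A cell induces a copy of $T_{n-1}$, so we may regard a section as a subset of $S_{n-1}$. Write $e(B,B')$ for the number of edges between disjoint sets $B$ and $B'$.

A section of a section has the form $Q=A\cap Y$, where $Y=c\cap c'$ and the cells $c,c'$ share no line. Let $i,i'$ be their positions, and put $Y'=\{\sigma\circ(i\,i'):\sigma\in Y\}$. Then
$$e(Q,A\setminus Q)\le|(A\cap c)\setminus Q|+|(A\cap c')\setminus Q|+\min\{|Q|,|A\cap Y'|\}.\tag{1}$$
Indeed, a vertex outside $Y$ has at most one neighbour in $Y$, and an edge leaving both $c$ and $c'$ must swap positions $i$ and $i'$.

For $\lambda\in\mathbb R$ and $U>0$, define the *excess*
$$G_{\lambda,U}(A)=\lambda|A|+|A|^2/U-2e(A).$$
For $G=G_{\lambda,U}$ and disjoint $B,B'$,
$$G(B\cup B')=G(B)+G(B')+2|B||B'|/U-2e(B,B').\tag{2}$$
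If $B$ lies in a cell disjoint from $B'$, then $e(B,B')\le|B'|$, so
$$G(B\cup B')\ge G(B)+G(B')-2(1-|B|/U)|B'|.\tag{3}$$

Call $A$ *$G$-critical* if $G(A)<0$, every proper subset has $G\ge0$, and $A$ is not contained in a cell. By (3), and by (1) and (2), a $G$-critical set satisfies
$$|B|<U\ \text{ for each section }B,\qquad G(Q)<4U\ \text{ for each section }Q\text{ of a section}.\tag{4}$$

The main example is $G_N:=G_{\binom N2-1,\,N!}$. For $N\ge2$ and $x=|B|/N!$,
$$G_N(B)=G_{N-1}(B)+(N-1)\,N!\,x(1-x).\tag{5}$$

Let $\psi(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. The graph induced by $L_m$ does not depend on $n$, and
$$G_N(L_m)=\sum_{\ell=2}^N(\ell-1)\,\ell!\,\psi(m/\ell!)\qquad\text{for }m\le(N+1)!.\tag{6}$$
To see this, write $m=jN!+r$ with $0\le r<N!$. In $S_{N+1}$, the set $L_m$ consists of $j$ full cells of the first row and a copy of $L_r$. A full cell $B$ has $G_N(B)=0$, and for it (3) is an equality whose last term vanishes. Hence $G_N(L_m)=G_N(L_r)$, and (6) follows from (5) by induction.

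## 3. The partitioning lemma and Theorem 1

**Lemma 4.** Let $b>1$, $G=G_{\lambda,U}$ and $G'=G_{\lambda-b+1,\,U/b}$. Let $A\subseteq S_n$ be nonempty, with $G(A)\le0$ and $G\ge0$ on all proper subsets. Suppose every section $B$ of $A$ satisfies $|B|<U$ and $G'(B)\ge0$. Then
$$d(A)\ge\frac n2\left(\max\Big\{b,\frac{|A|}U\Big\}-1-\frac{G(A)}{|A|}\right).$$

*Proof.* Fix a position $i$. List the sections in row $i$ as $A_1,\dots,A_n$ in nonincreasing order of size. Put
$$x_v=|A_v|/U<1,\qquad \mu=\sum_vx_v,\qquad S=\sum_vx_v^2,\qquad t_v=\sum_{w>v}x_w.$$
We have
$$G(A_v)=G'(A_v)+(b-1)Ux_v(1-x_v)\ge(b-1)Ux_v(1-x_v).$$
Remove $A_1,\dots,A_r$ in turn, using (3). What remains is a proper subset of $A$, so
$$\sum_{v\le r}(1-x_v)\big((b-1)x_v-2t_v\big)\le0\qquad(1\le r\le n).$$
The weights $x_v/(1-x_v)$ are nonnegative and nonincreasing. Abel summation with these weights gives
$$0\ge\sum_vx_v\big((b-1)x_v-2t_v\big)=bS-\mu^2.$$
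Also $S\le\mu$, so $bS\le\min\{\mu^2,b\mu\}$.

Let $e_i$ count the edges of $A$ that change position $i$. Since $e(A)=e_i+\sum_ve(A_v)$,
$$\begin{aligned}2e_i&=\sum_vG'(A_v)-G(A)+U\big((b-1)\mu+\mu^2-bS\big)\\&\ge|A|\big(\max\{b,\mu\}-1\big)-G(A).\end{aligned}$$
Each edge changes exactly two positions, so $\sum_ie_i=2e(A)$. Summing over $i$ proves the lemma. ∎

**Proof of Theorem 1.** The inequality says that $G_N\ge0$. This is trivial for $N=1$. Choose a counterexample minimising $N$, then $|A|$, then $n$. It is $G_N$-critical, so by (4), Lemma 4 applies with $b=N$ and $G'=G_{N-1}$.

Put $\mu=|A|/N!$ and $X=-G_N(A)/|A|>0$. The lemma gives
$$N(N-1)+2(\mu-1)+2X=2d(A)\ge n\big(\max\{N,\mu\}-1+X\big).$$
Since $2d(A)\le n(n-1)$, we have $n\ge N+1\ge3$. Hence
$$n\big(\max\{N,\mu\}-1\big)<N(N-1)+2(\mu-1).$$
This is impossible if $n\ge N+2$. If $n=N+1$, it forces $\mu>n/2$, that is, $|A|>n!/2$. But in this case
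$$G_N(A)=|\partial A|-|A|(n!-|A|)/N!$$
is invariant under complementation. So the complement of $A$ is a smaller counterexample, a contradiction.

By (6), equality holds for $L_{jN!}$ when $j\le N+1$, which gives the conjecture for these sizes.

Finally, suppose $|A|=N!$ with $N\ge2$ and $G_N(A)=0$. Delete the positions on which $A$ is constant, leaving $n'$ positions. All sections now have size less than $N!$, so Lemma 4 gives $\binom N2\ge n'(N-1)/2$. Thus $n'\le N$, and $A$ is a coset. ∎

Theorem 1 and (5) give, for $N\ge2$,
$$G_N(B)\ge(N-1)\,|B|\,(1-|B|/N!).\tag{7}$$

## 4. Sets without large sections

**Lemma 5.** Let $n\ge N+1$. If $A\subseteq S_n$ is nonempty and all its sections have size at most $N!/2$, then
$$d(A)\le\binom N2-\frac N4+32N^{1/4}\frac{|A|}{N!}.$$

*Proof.* Put $U_N=\frac1{32}\prod_{\ell=2}^N(\ell-\frac14)$. Since $(1-1/\ell)^{1/4}\le1-1/(4\ell)$, we have
$$32\le N!/U_N\le32N^{1/4}.$$
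It suffices to show $G(A)\ge0$ for $G=G_{\binom N2-N/4,\,U_N}$. Choose a counterexample to this statement minimising $N$, then $|A|$. The hypothesis forces $N\ge2$. Every set $B$ satisfies
$$G(B)\ge G_N(B)+(1-N/4)|B|+31|B|^2/N!.\tag{8}$$
By (7), it follows that $G(B)\ge N|B|/4$ whenever $|B|\le N!/2$. In particular, $A$ is not contained in a cell, so it is $G$-critical.

For a section $Q$ of a section, (4) now gives $N|Q|/4<4U_N\le N!/8$. Hence $|Q|<(N-1)!/2$. Every nonempty section of $A$ therefore satisfies the hypothesis with $(n-1,N-1)$ in place of $(n,N)$.

By minimality of $N$, Lemma 4 applies with $b=N-\frac14$. It gives
$$d(A)\ge\tfrac12(N+1)\big(N-\tfrac54\big)=\binom N2+\frac{3N-5}8.$$
Theorem 1 then gives $|A|/N!>3N/8$. By (8), $G(A)>0$, a contradiction. ∎

**Lemma 6.** Let $C=5000$ and $n\ge N+2$. If $A\subseteq S_n$ is nonempty and all its sections have size at most $10N!$, then
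$$d(A)\le\binom N2+C+\frac{|A|}{2N!}.$$

*Proof.* Let $G=G_{\binom N2+C,\,2N!}$. Choose a counterexample minimising $N$, then $|A|$, and put $\mu=|A|/N!$. Theorem 1, applied with $N$ and with $N+1$, gives
$$C+\frac\mu2<\mu-1,\qquad C+\frac\mu2<N-1+\frac\mu{N+1}.$$
Thus $\mu>10$, $N>C$ and $\mu<4N$. In particular $A$ is $G$-critical, and by (4) its sections have size less than $2N!$.

For a section $Q$ of a section, (4) gives
$$G_N(Q)+C|Q|\le G(Q)<8N!.$$
This first yields $|Q|<N!/10$. Then (7) yields $0.9N|Q|<8N!$, so $|Q|<10(N-1)!$. By minimality of $N$, Lemma 4 applies with $b=N$, and
$$d(A)\ge\tfrac12(N+2)(N-1)=\binom{N+1}2-1.$$
On the other hand, Lemma 5 applies to $A$ with $N+1$ in place of $N$. It gives
$$d(A)\le\binom{N+1}2-\frac{N+1}4+128(N+1)^{1/4}.$$
These two bounds are incompatible for $N>5000$. ∎

From now on, for a given $N$, call $\mu(B)=|B|/N!$ the *mass* of $B$, and write $D(B)=G_N(B)/N!$. Suppose $n'\ge N+1$, and $Z\subseteq S_{n'}$ has mass $z$ and no section of mass greater than $1/2$. Lemma 5 gives
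$$D(Z)\ge z\big(N/4-1-32N^{1/4}z\big).\tag{9}$$

**Proof of Theorem 3.** The hypothesis says $D(A)\le\varepsilon N$. Start with $B=A$, and repeat the following while $B\subseteq S_{n'}$ with $n'>N$. If $B$ has a section $B'$ of mass greater than $1/2$, discard $Z=B\setminus B'$ and continue with $B'\subseteq S_{n'-1}$. Otherwise discard $Z=B$, put $B'=\emptyset$, and stop.

In both cases (9) applies to $Z$, with $z\le1$. By (3) and $N\ge6000$,
$$D(B)\ge D(B')+z\big(N/4-3-32N^{1/4}\big)\ge D(B')+Nz/5.$$
Since $D\ge0$, the total discarded mass is at most $5\varepsilon$. What remains lies in an $(n-N)$-coset. ∎

## 5. Proof of Theorem 2

A function on $S_n$ is *linear* if it is a linear combination of indicators of cells. We use two published results.

**Fact A (Diaconis–Shahshahani [4]; see also [1, 5]).** For $n\ge4$, all eigenvalues of the Laplacian $\Lambda$ of $T_n$ on the orthogonal complement of the linear functions are at least $2n-2$.

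**Fact B (Filmus [6, Theorem 1.5]).** There are absolute constants $K_1,K_2$ with the following property. Let $f:S_n\to\{0,1\}$ satisfy $\mathbb E(f-g)^2\le\epsilon$ for some linear $g$. Suppose $\delta\le\mathbb Ef\le1-\delta$, where $\delta\ge K_1\sqrt\epsilon$. Then $f$ differs from the indicator of a union of cells in one line on at most a $K_2\epsilon/\delta$ fraction of $S_n$.

Fix an integer $k\ge2$. Call a set $A$, in any symmetric group, *$k$-good* if
$$\Delta_N(A):=G_N(A)-\sum_{\ell=k}^N(\ell-1)\,\ell!\,\psi(|A|/\ell!)\ge0\qquad\text{for all }N\ge1.$$
Otherwise call it *$k$-bad*.

**Proposition 7.** There is an absolute constant $N_0\ge2$ such that, for every $k\ge2$, a smallest $k$-bad set (if one exists) has size greater than $k!$ and at most $N_0!$.

**Deduction of Theorem 2.** Put $K=N_0!$. By the proposition, every set is $N_0$-good. Let $m=|A|$, and compare with (6) for large $N$:
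$$|\partial A|-|\partial L_m|=G_N(A)-G_N(L_m)\ge-\sum_{\ell=2}^{N_0-1}(\ell-1)\,\ell!\,\psi(m/\ell!).$$
The sum is less than $K$, and it vanishes when $K$ divides $m$. This proves parts 1 and 2.

By (6), the $2$-bad sets are exactly the counterexamples to the conjecture (use the monotonicity of $\Delta_N$ noted below). A smallest one has size at most $K$, and it is connected by (12) below. It is therefore constant outside at most $2K$ positions. This proves part 3. ∎

The rest of the paper proves Proposition 7.

### Step 1. A minimal bad set

Choose a $k$-bad set $A\subseteq S_n$ minimising $|A|$, then $n$. It is not contained in a cell.

Theorem 1 gives $\Delta_N\ge0$ for $N<k$. For $N\ge k$, (5) shows that $\Delta_N(A)\le\Delta_{N-1}(A)$, with equality if $|A|\le N!$. Hence $|A|>k!$. Define $N$ by $N!<|A|\le(N+1)!$. Then $N\ge k$, $n\ge N+1$ and $\Delta_N(A)<0$.

We derive a contradiction when $N$ is large. All $o(\cdot)$ and $O(\cdot)$ terms refer to $N\to\infty$ and are uniform in $k$, $n$ and $A$.

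Define
$$\eta(x)=\sum_{\ell=k}^{N-1}(\ell-1)\frac{\ell!}{N!}\,\psi\Big(\frac{xN!}{\ell!}\Big),\qquad R(x)=(N-1)\psi(x)+\eta(x).$$
Both functions are even and $1$-periodic, and $0\le\eta\le1/4$. With $J=\mu(A)$, we have
$$D(A)<R(J)\le N/4,\qquad D(B)\ge R(\mu(B))\ \text{ whenever }|B|<|A|.\tag{10}$$
Since $D(A)\ge0$, the mass $J$ is not an integer. Write $J=j+y$ with $j\ge1$ an integer and $0<y<1$.

A direct calculation gives
$$\omega(a,b):=\psi(a)+\psi(b)-\psi(a+b)=\begin{cases}2\{a\}\{b\}&\text{if }\{a\}+\{b\}\le1,\\2(1-\{a\})(1-\{b\})&\text{otherwise.}\end{cases}$$
In particular, $\omega(a,b)\ge2\psi(a)\psi(b)\ge0$. So $\eta$ is subadditive, and
$$R(a)+R(b)-R(a+b)\ge(N-1)\,\omega(a,b).\tag{11}$$
By (2), (10) and (11), every nonempty proper subset $B\subset A$ of mass $x$ satisfies
$$\frac{e(B,A\setminus B)}{N!}>x(J-x)+\frac{N-1}2\,\omega(x,J-x).\tag{12}$$

If $B$ is a section, the left side is at most $J-x$, so $x<1$. If also $x>y$, then $\omega(x,J-x)=2(1-x)(x-y)$, and (12) gives $J-x>(N-1)(x-y)$. Therefore
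$$\text{every section of }A\text{ has mass less than }\min\{1,\ y+j/N\}.\tag{13}$$

### Step 2. An identity when $n=N+1$

When $n=N+1$, consider the quadratic form
$$\Phi(f)=\langle f,(\Lambda-n)f\rangle+\frac1{N!}\Big(\sum_\sigma f(\sigma)\Big)^2,$$
where the inner product is unnormalised. Then $\Phi(1_B)=G_N(B)$. Every cell $c$ satisfies $(\Lambda-n)1_c=-1$ and $|c|=N!$. It follows that adding a linear function to $f$ does not change $\Phi(f)$.

Let $W$ be a union of $r$ cells in one line. Put $P=A\setminus W$ and $H=W\setminus A$, with masses $p$ and $h$. Then $J=r+p-h$. Expanding $\Phi(1_A)=\Phi(1_P-1_H)$ gives
$$D(A)=D(P)+D(H)-2ph+\frac{2e(P,H)}{N!}\ge D(P)+D(H)-2ph.\tag{14}$$

### Step 3. The mass satisfies $J\le N^{2/3}$

If $n\ge N+2$, then (13) and Lemma 6 give $D(A)\ge J(J/2-C-1)$. By (10), $J=O(\sqrt N)$.

Now suppose $n=N+1$ and $J>N^{2/3}$. Complementation preserves both $D(A)$ and $R(J)$, so $J\le n/2$ by minimality. Let $f^\perp$ be the component of $1_A$ orthogonal to the linear functions. By Fact A,
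$$(n-2)\langle f^\perp,f^\perp\rangle\le\Phi(f^\perp)=G_N(A)\le N\cdot N!/4.$$
So Fact B applies with $\epsilon=1/n$ and $\delta=J/n$. It provides a set $W$ as in Step 2 with $p+h=O(N^{1/3})$.

We may take $W$ to consist of those cells of its line in which $A$ has mass greater than $1/2$, since this choice minimises $p+h$. For large $N$ we have $p,h<J$ and $11\le r\le(\frac12+o(1))N$.

Suppose a set $B$ lies in $s\le N$ cells of a line, with sections $B_v$ of mass $x_v\le1/2$. We have $e(B_v,B_w)\le\min\{|B_v|,|B_w|\}$ and
$$2\big(\min\{x_v,x_w\}-x_vx_w\big)\le\psi(x_v)+\psi(x_w).$$
Hence (2) and (10) give
$$D(B)\ge\sum_vR(x_v)-(s-1)\sum_v\psi(x_v)\ge\eta(\mu(B))+\frac{N-s}2\,\mu(B).$$
Apply this to $P$ with $s=n-r$, and to $H$ with $s=r$. Together with (10), we obtain
$$u:=\frac{D(P)-\eta(p)}{N-1}\ge\max\Big\{\psi(p),\frac{5p}{N-1}\Big\},\qquad w:=\frac{D(H)-\eta(h)}{N-1}\ge\max\Big\{\psi(h),\frac h5\Big\}.$$
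By (10), (14) and $\eta(J)\le\eta(p)+\eta(h)$,
$$\psi(p-h)>u+w-\frac{2ph}{N-1}.$$
Since $p=o(N)$ and $h\le5w$, the subtracted term is at most $w/2$. Thus $u+w/2<1/4$, and so $u,w\le1/2$.

The subtracted term is also at most $2uw$. The function $u+w-2uw$ is nondecreasing in each variable on $[0,\frac12]^2$, so
$$\psi(p-h)>u+w-2uw\ge\psi(p)+\psi(h)-2\psi(p)\psi(h)\ge\psi(p-h).$$
This contradiction proves $J\le N^{2/3}$.

### Step 4. The set $A$ is covered by $j+1$ cells

Let $B\subseteq S_{n'}$, where $n'\ge N+1$. Suppose $\mu(B)\le N^{2/3}$ and all sections of $B$ have mass at most $1$. Repeatedly remove from the current set a section of mass greater than $1/2$, until there is none. This produces pieces $B_1,\dots,B_s$ in distinct cells $c_1,\dots,c_s$, with masses $x_1,\dots,x_s$, and a remainder of mass $z$.

By (7),
$$D(B_a)\ge(N-1)x_a(1-x_a)\ge(N-1)(1-x_a)/2.$$
The loss in (3) on removing $B_a$ is at most $2(1-x_a)N^{2/3}$, which is $o(1)D(B_a)$. Applying (9) to the remainder gives
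$$D(B)\ge(1-o(1))\Big(\sum_aD(B_a)+\frac{Nz}4\Big).\tag{15}$$

Take $B=A$. By (10) and (15),
$$\sum_ax_a(1-x_a)+z/4\le y(1-y)+o(1).$$
Put $\theta=\min\{1/4,\ 1-y-j/N\}$. By (13), the left side is at least $\theta J$. Since $J\ge1+y$,
$$\theta\le\frac{y(1-y)}{1+y}+o(1)\le\min\Big\{\frac15,\frac{1-y}2\Big\}+o(1).$$
As $j/N=o(1)$, this forces $y=1-o(1)$. Hence $D(A)=o(N)$, and (15) gives
$$z=o(1),\qquad\sum_a(1-x_a)=o(1),\qquad D(B_1)=o(N).$$
The integer $s=J-z+\sum_a(1-x_a)$ therefore equals $j+1$.

**Claim.** If $Z\subseteq A$ has mass $o(1)$, and each vertex of $Z$ has at most $j+1$ neighbours in $A\setminus Z$, then $Z$ is empty.

Indeed, if $Z$ has mass $\zeta>0$, then (12) gives $(j+1)\zeta>(N-1)\zeta(y-\zeta)$. This is false because $j\le N^{2/3}$ and $y-\zeta=1-o(1)$.

A vertex of the remainder has at most one neighbour in each piece. By the claim,
$$A\subseteq c_1\cup\dots\cup c_{j+1}.$$

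### Step 5. The case $n=N+1$

Every cell has mass $1$, and two cells sharing no line intersect in mass $1/N$. If $c_1$ shares no line with any other $c_a$, then $J\le x_1+j(1-1/N)$. This says $x_1\ge y+j/N$, contrary to (13).

So some line contains exactly $r\ge2$ of the cells $c_a$. Let $W$ be their union, and use the notation of Step 2. Each of the other $t=j+1-r$ cells meets $W$ in mass at least $1/N$. Hence $p\le t(1-1/N)$.

Put $\beta=t-p$. Then $(N-1)\beta\ge p$ and $\beta+h=1-y<1$. Consequently
$$\omega(p,-h)=\omega(\beta,h)=2\beta h.$$
Both $P$ and $H$ are smaller than $A$. By (14), (10) and (11),
$$D(A)\ge R(p)+R(-h)-2ph\ge R(J)+2(N-1)\beta h-2ph\ge R(J).$$
This contradicts (10).

### Step 6. The case $n\ge N+2$

Regard $B_1=A\cap c_1$ as a subset of $S_{n-1}$, where $n-1\ge N+1$. Its mass is $1-o(1)$ and less than $1$, and $D(B_1)=o(N)$. By (15), the procedure of Step 4 applied to $B_1$ produces exactly one piece
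$$Q=A\cap c_1\cap c',$$
and this piece has mass $q=1-o(1)$.

Let $Y=c_1\cap c'$, and let $Y'$ be as in (1). By (1), (12) and (13),
$$(1-o(1))\,j=q(J-q)<2(1-q)+\min\{q,\ \mu(A\cap Y')\}.$$
Thus $j=1$ and $\mu(A\cap Y')\ge1-o(1)$.

The cosets $Y$ and $Y'$ are disjoint and $J<2$, so $A\setminus(Y\cup Y')$ has mass $o(1)$. Each of its vertices has at most two neighbours in $Y\cup Y'$. By the claim, $A\subseteq Y\cup Y'$.

The graph induced by $Y\cup Y'$ is the Cartesian product of $T_{n-2}$ with an edge. So is the graph induced by two cells in one row of $T_{n-1}$. Hence $S_{n-1}$ contains a set with the same size and the same number of edges as $A$. That set is $k$-bad, contradicting the minimality of $n$.

Both cases are impossible once $N\ge N_0$, for an absolute constant $N_0$. Therefore $|A|\le(N+1)!\le N_0!$. This proves Proposition 7, and with it Theorem 2. ∎

## References

1. N. Atzmon, D. Ellis and D. Kogan, *An isoperimetric inequality for conjugation-invariant sets in the symmetric group*, arXiv:1409.4542.
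2. L. Ben Efraim, *Isoperimetric inequalities, Poincaré inequalities and concentration inequalities on graphs*, doctoral thesis, Hebrew University of Jerusalem, 2009.
3. P. Diaconis and L. Saloff-Coste, *Logarithmic Sobolev inequalities for finite Markov chains*, Ann. Appl. Probab. 6 (1996).
4. P. Diaconis and M. Shahshahani, *Generating a random permutation with random transpositions*, Z. Wahrsch. Verw. Gebiete 57 (1981), 159–179.
5. D. Ellis, Y. Filmus and E. Friedgut, *Low-degree Boolean functions on $S_n$, with an application to isoperimetry*, Forum Math. Sigma 5 (2017); arXiv:1511.08694.
6. Y. Filmus, *Boolean functions on $S_n$ which are nearly linear*, Discrete Analysis 2021:25; arXiv:2107.07833.
7. Y. Filmus, G. Kindler, N. Lifshitz and D. Minzer, *Hypercontractivity on the symmetric group*, arXiv:2009.05503.
8. S. Hart, *A note on the edges of the $n$-cube*, Discrete Math. 14 (1976), 157–163.
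9. P. Keevash and E. Long, *A stability result for the cube edge isoperimetric inequality*, arXiv preprint, March 2017.
10. T.-Y. Lee and H.-T. Yau, *Logarithmic Sobolev inequality for some models of random walks*, Ann. Probab. 26 (1998).
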